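# Universal completions of representations of $\mathrm{GL}_n(F)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a finite extension of $\mathbf Q_p$ and $\Pi$ an admissible unitary Banach representation of $\mathrm{GL}_n(F)$. We prove that $\Pi$ is the universal unitary completion of its locally analytic vectors if and only if these are killed by an ideal of finite codimension in the centre of the enveloping algebra. The proof rests on a maximum principle for nilpotent Higgs fields on the Fargues–Fontaine curve.

## Introduction

### 0.1. Notation

The prime $p$ is arbitrary. The field $F$ has degree $d$ over $\mathbf Q_p$, uniformizer $\pi$ and residue field $\mathbf F_q$. Put $G=\mathrm{GL}_n(F)$ and $N=dn^2$. Let $\mathfrak g=\mathrm M_n(F)$, viewed as a Lie algebra over $\mathbf Q_p$, and let $Z(\mathfrak g)$ be the centre of its enveloping algebra.

Representations have coefficients in a finite extension $L$ of $\mathbf Q_p$. For an admissible Banach representation $\Pi$, we write $\Pi^{\rm an}$ for the space of locally $\mathbf Q_p$-analytic vectors, with its inductive limit topology. It is *$Z(\mathfrak g)$-finite* if an ideal of finite codimension in $Z(\mathfrak g)$ kills it.

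### 0.2. Unitary completions and infinitesimal characters

**Theorem 0.1.** *For an admissible unitary Banach representation $\Pi$ of $\mathrm{GL}_n(F)$, the following are equivalent.*

(i) *$\Pi$ is the universal unitary completion of $\Pi^{\rm an}$: every continuous $G$-equivariant linear map from $\Pi^{\rm an}$ to a unitary Banach representation has a unique continuous extension to $\Pi$.*

(ii) *$\Pi^{\rm an}$ is $Z(\mathfrak g)$-finite.*

**Corollary 0.2.** *On the representations satisfying* (ii)*, the functor $\Pi\mapsto\Pi^{\rm an}$ is fully faithful, and $\mathrm{End}_G(\Pi)$ is finite-dimensional.*

**Remark 0.3.** (i) Universal completions were introduced by Emerton [Em]. Colmez and Dospinescu [CD] proved property (i) for representations of $\mathrm{GL}_2(\mathbf Q_p)$ that have a central character and are residually of finite length. Given a central character, their finiteness hypothesis is equivalent to (ii); see the introduction of [DPS2]. Their proof uses the $p$-adic local Langlands correspondence, and they record Emerton's question whether the result extends to $\mathrm{GL}_n(\mathbf Q_p)$. Breuil and Herzig [BH, Prop. 3.1] showed that universal completion commutes with parabolic induction, under suitable hypotheses.

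(ii) Theorem 0.1 determines exactly when Emerton's question has a positive answer, for every $n$ and $F$. It assumes neither finite length nor a central character.

(iii) The candidates for the $p$-adic Langlands correspondence constructed in [CEG+] have an infinitesimal character [DPS1]. They are therefore determined by their locally analytic vectors.

**Question 0.4.** Does Theorem 0.1 hold for every split reductive group? We do not settle this: Chapter IV is specific to $\mathrm{GL}_n$.

### 0.3. The steps of the proof

Think of $M_{\rm rig}=(\Pi^{\rm an})^*$ as the sections of a sheaf on a noncommutative open polydisc, and of $M=\Pi^*$ as the bounded sections. We must show that a bounded $G$-stable subset $\mathcal B$ of $M_{\rm rig}$ is bounded in $M$. One reduces to the case where $M$ is pure, of dimension $e$.

If $\mathcal B$ is a counterexample, Chapters I and II construct a set $\Sigma$ of valuations that records where $\mathcal B$ is large near the boundary. Purity gives a maximum principle for $\Sigma$. Chapter III identifies the points of $\Sigma$ with Higgs fields on the Fargues–Fontaine curve, and shows that they are nilpotent, with orbits of dimension at most $2e$.

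In Chapter IV we show that such Higgs fields depend on at most $e$ parameters. This forces the maximum principle to hold along discs of unipotent modifications. A chain of such discs leads from any point to an arbitrarily small Higgs field, where $\mathcal B$ cannot be large.

Several ingredients have antecedents. The transfer of Casimir relations to characteristic $p$, and the torsion-freeness in Lemma I.1, follow Sorgdrager [So], who builds on [ST]. Proposition III.3 is a variant of the Bernstein inequality of Ardakov and Wadsley [AW]. Proposition IV.1 is an analogue of Laumon's theorem on the global nilpotent cone [La]. The key to §IV.3 is the bundle-theoretic form of the surjectivity of the Gross–Hopkins period map [GH].

## I. Gauges on Iwasawa modules

This chapter contains the noncommutative estimates. Only a compact open subgroup of $G$ is involved.

### I.1. Almost commutative rings

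Let $\mathfrak h=p^2\mathrm M_n(\mathcal O_F)$, with $\mathbf Z_p$-basis $X_1,\dots,X_N$. Put $H_m=\exp(p^m\mathfrak h)$ and $\Lambda_m=\mathbf Z_p[[H_m]]$, with maximal ideal $\mathfrak m_m$. Set
$$z_{i,m}=\exp(p^mX_i)-1,\qquad J_m=(p,z_{1,m}^{p^m},\dots,z_{N,m}^{p^m}).$$
Let $A=\mathbf F_p[[\mathfrak h]]=\mathbf F_p[[z_1,\dots,z_N]]$, where $z_i=[X_i]-1$, and let $A_s=A[[T_1,\dots,T_s]]$.

The map $X\mapsto\exp(p^mX)$ induces a surjective ring homomorphism $A\to\Lambda_m/J_m=\mathbf F_p[H_m/H_{2m}]$. For $g\in A_s$, let $g_m\in\Lambda_m[[T]]$ be a lift of its image. We have
$$g_{m+1}\equiv(g^p)_m \bmod J_m\quad(g\in A),\qquad \mathfrak m_0^{(j+N)p^m}\subset\mathfrak m_m^j\Lambda_0.\tag{1}$$

A finitely generated module over an Auslander regular ring is *pure* if all its nonzero submodules have the same grade. We use two standard results.

- **(B)** Over a complete filtered ring whose graded ring is a polynomial ring over a field, a finitely generated module is pure if and only if it has a good filtration with pure graded module. The two dimensions then agree [Bj, Th. 3.8].
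- **(G)** Let $Q$ be pure of grade $j$, inside a module whose finitely generated submodules are all pure. Among the finitely generated submodules $Q'\supset Q$ with $Q'/Q$ of grade $\ge j+2$, there is a largest one (Gabber; [BE, Th. 1.14]).

Until Chapter V, $M^+$ is a nonzero finitely generated $\Lambda_0$-module without $p$-torsion, such that $\overline M=M^+/p$ is pure of dimension $e$. Put $M=M^+[1/p]$, $M_s^+=M^+[[T_1,\dots,T_s]]$ and $M_s=M_s^+[1/p]$.

### I.2. Weighted filtrations

Take finitely many $g_i$ in the maximal ideal of $A_s$, including all the variables, with weights $w_i\in\mathbf Q_{>0}$. Whenever such data are fixed, **we take $m$ large, and then a real number $P$ large**.

Adjoin a central variable $u_i$ for each $g_i$ that is not a variable, and put $u_i=0$ for the others. Let $R=\Lambda_m[[T,u]]$ and $y_i=g_{i,m}+u_i$. Filter $R$ by giving $y_i$ the weight $p^mw_i$ and $p$ the weight $P$.

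**Lemma I.1.** *We have $\operatorname{gr}R=\mathbf F_p[\bar p,\bar y]$. Let $Q$ be an $R$-module without $p$-torsion, with the valuation $\omega_P$ defined by finitely many weighted generators. There are $P_0$, a topological $\mathbf Z_p$-basis $(e_\alpha)$ and numbers $d_\alpha\to\infty$ such that, for all $P\ge P_0$,*
$$\omega_P\Big(\sum c_\alpha e_\alpha\Big)=\min_\alpha\,(Pv_p(c_\alpha)+d_\alpha),\tag{2}$$
*and $\operatorname{gr}Q=\operatorname{gr}(Q/p)[\bar p]$. The same holds for $R=\Lambda_0$, with the $z_{i,0}$ of weight $1$.*

*Proof.* Commutators lie in $J_m$ (in $(p,\mathfrak m_0^3)$ for the last assertion), so the symbols $\bar y_i$ commute. By completeness, an element of weight $\ge c$ is a convergent sum of ordered monomials $p^ay^\alpha$ of weight $\ge c$. The $y^\alpha$ form a topological basis of $R$, which gives the first assertion.

Choose monomial multiples $e_\alpha$ of the generators whose symbols form a basis of $\operatorname{gr}(Q/p)$. They form a topological basis of $Q$, since $Q$ has no $p$-torsion. The finitely many defining relations of $\operatorname{gr}(Q/p)$ lift to $Q$ up to terms in $pQ$, and these terms have higher weight for large $P$. So $\operatorname{gr}Q$ is a quotient of $\operatorname{gr}(Q/p)[\bar p]$. Successive approximation and uniqueness of expansions give (2). ∎

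A bar denotes the induced valuation or map modulo $p$.

**Lemma I.2.** *Let $Q,Q'$ have valuations of the form (2) for $P\ge P_0$. Let $\phi:Q\to Q'$ be $\mathbf Z_p$-linear, with $\omega'_{P_0}\circ\phi\ge\omega_{P_0}$ and $\bar\omega'\circ\bar\phi\le\bar\omega+c$. Then $\omega'_P\circ\phi\le\omega_P+c$ for $P>P_0+c$.*

*Proof.* Write $\mu=\sum p^a\mu_a$ and $\phi(\mu_a)=\mu'_a+p\mu''_a$, where $\mu_a$ and $\mu'_a$ have coordinates in $\{0,\dots,p-1\}$. By (2), $\omega'_P(\sum p^a\mu'_a)\le\omega_P(\mu)+c$. On the other hand $\omega'_P(p\mu''_a)\ge\bar\omega(\bar\mu_a)+P-P_0$, so the remaining terms have larger valuation. ∎

### I.3. Gauges

A *gauge of level $(m,P)$* is an ultrametric function $\nu:M_s\to\mathbf R\cup\{+\infty\}$, nonnegative on $M_s^+$, such that
$$\nu(p\mu)=\nu(\mu)+P,\qquad \nu(a\mu)\ge\nu(\mu)\quad(a\in\Lambda_m[[T]]).$$
For $g$ in the maximal ideal of $A_s$ and $w\in\mathbf Q_{>0}$, it *satisfies $[g\ge w]$* if $\nu(g_m\mu)\ge\nu(\mu)+p^mw$ for all $\mu$. Define $[g\le w]$ and $[g=w]$ likewise. A *system* is a finite set of such conditions that includes a lower bound for each variable.

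Suppose $\nu$ satisfies $[z_i\ge r]$ for all $i$, and put $\eta=\min(P,rp^{2m})-rp^m$. Then $J_m$ increases $\nu$ by at least $\eta+rp^m$. By the Leibniz rule, an $l$-fold commutator increases $\nu$ by at least $l\eta$. Since $\eta/p^m$ is as large as we wish, the choices of lifts and the order of factors do not matter.

For the rest of this section we omit the factor $p^m$ from weights and the subscript $m$ from lifts. There are two operations on a gauge $\nu$.

- *Imposing $[g\ge w]$* replaces the filtration $\{\nu\ge c\}$ by $\sum_i g^i\{\nu\ge c-iw\}$.
- If $\nu$ satisfies $[h\ge w]$, *localizing at $h$* replaces $\nu$ by the increasing limit of $\nu(h^j\mu)-jw$. The result satisfies $[h=w]$.

The identity $h^ja=\sum_l\binom jl\operatorname{ad}(h)^l(a)h^{j-l}$ and its mirror image show that both operations yield gauges and preserve lower bounds. They also show that localization preserves equalities.

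For a system of lower bounds, the smallest gauge is the valuation $\omega_P$ of §I.2 on $M_s$. Here the $u_i$ act by $0$ and the generators have weight $0$. If there are also equalities, the smallest gauge is obtained from $\omega_P$ by localizing at each of them.

**Lemma I.3.** *Fix a system of lower bounds and a pair $(a,w)$. Let $\omega'_P$ be the smallest gauge after adding $[a\ge w]$. Let $\omega''_P$ be the smallest gauge after adding instead a variable $U$ with $[U\ge1]$ and $[aU=w+1]$. Then $\min(\omega'_P,\omega''_P)\le\omega_P+O(1)$ on $M_s$, uniformly in large $P$.*

*Proof.* First work modulo $p$. Let $\mathrm{Fil}^c=\{\bar\omega\ge c\}$, and let $\mathcal F_j$ be the Rees module of the good filtration
$$\mathrm{Fil}_j^c=\sum_{i\le j}a^i\,\mathrm{Fil}^{c-iw}.$$
By the commutator estimate, $a$ induces linear surjections $\mathcal F_j/\mathcal F_{j-1}\to\mathcal F_{j+1}/\mathcal F_j$. The Rees ring is noetherian, so they are bijective for $j>j_0$.

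Suppose $\bar\omega'(\mu)\ge c$ and $\bar\omega(\mu)<c-j_0w$. Then $\mu\in\mathrm{Fil}_j^c\setminus\mathrm{Fil}_{j-1}^c$ for some $j>j_0$. Hence, for every $i$,
$$a^i\mu\notin\mathrm{Fil}_{j+i-1}^{c+iw}\supset\mathrm{Fil}_i^{c+iw}.$$
Let $\omega^U$ be the valuation attached to the additional lower bounds $[U\ge1]$, $[aU\ge w+1]$. The last relation implies $\bar\omega^U((aU)^i\mu)-i(w+1)<c$.

Apply Lemma I.2 to $\mu\mapsto(\mu,(aU)^i\mu)$, with the valuation $\min(\omega',\omega^U-i(w+1))$ on the target. Neither $P_0$ nor the constant $j_0w$ depends on $i$, so we may let $i\to\infty$. ∎

**Lemma I.4.** *Let $\nu$ be a gauge on $M_s$ satisfying a system.*

(i) *If $\nu$ satisfies $[h\le w]$, it extends to a gauge on $M_{s+1}$ satisfying the same lower bounds, together with $[U\ge1]$ and $[hU=w+1]$.*

(ii) *Let $\Phi=\sum_{l\le j}h_lT^l\in A_s[T]$, with $j\ge1$. Suppose $\nu$ satisfies $[h_j\le w]$, and $[h_l\ge w+(j+1)\varepsilon]$ for $l<j$. For any $\kappa$, it extends to a gauge satisfying the same lower bounds and equalities, together with $[T\ge\varepsilon]$ and $[\Phi\ge\kappa]$.*

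*Proof.* (i) Take the Gauss extension with $U$ of weight $1$, impose $[hU\ge w+1]$, and localize at $hU$. If $\mu\in M_s$ has new value $>c$, then for some $j$ we have $h^j\mu=\sum_{i\le j}h^i\mu_i$ with $\nu(\mu_i)\ge c+(j-i)w$. By $[h\le w]$, the element $h^{j-1}\mu-\sum_{i\ge1}h^{i-1}\mu_i$ has value $\ge c+(j-1)w$. Induction on $j$ gives $\nu(\mu)\ge c$.

(ii) Take the Gauss extension with $T$ of weight $\varepsilon$, impose $[\Phi\ge\kappa]$, and localize to restore the equalities. It suffices to show that $\mu=\mu'+\Phi\mu''$, with $\mu\in M_s$, implies $\nu(\mu)\ge\nu(\mu')$. Suppose the term in $T^l$ realizes $\nu(\mu'')$. Comparing terms in $T^{l+j}$ gives $\nu(\mu')\le\nu(\mu'')+w+j\varepsilon$. The constant term of $\Phi\mu''$ has at least this value, which proves the claim. ∎

## II. The boundary support of a bounded set

We now pass from gauges to valuations on the commutative ring $A$, and prove the maximum principle.

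### II.1. Large systems

Let $\omega_{r,P}$ be the valuation on $M$ for which the $z_{i,0}$ have weight $r$ and the generators of $M^+$ have weight $0$. The completion $M_{\rm rig}$ of $M$ for all the $\omega_{1,P}$ is the extension of scalars of $M$ to the distribution algebra of $H_0$ [ST]. By (1), a gauge with $[z_i\ge r]$ for all $i$ satisfies
$$\nu\ge\omega_{r,P}-r(N+1)p^m\quad\text{on }M.\tag{3}$$
It therefore extends by continuity to $M_{\rm rig}$.

Suppose that $G$ acts on $M^+$, extending the action of $H_0$. **Until the end of Chapter IV, $\mathcal B$ is a bounded $G$-stable subset of $M_{\rm rig}$ contained in no $p^{-c}M^+$.**

Put $b(P)=\inf_{\mathcal B}\omega_{1,P}$. By (2), $b(P)/P$ decreases to $-\infty$. Hence
$$\inf_{\mathcal B}\omega_{2,P}-b(P)=2b(P/2)-b(P)$$
is unbounded along the powers of $2$. Fix a sequence $\mathbf P$ along which it tends to $+\infty$.

A system is *large* if, for infinitely many $m$, there is a constant $c$ with the following property: for infinitely many $P\in\mathbf P$, some gauge $\nu$ of level $(m,P)$ satisfies the system and has $\inf_{\mathcal B}\nu\le b(P)+c$. The system $[z_i\ge1]_i$ is large, as $\omega_{1,P}$ shows. The system $[z_i\ge2]_i$ is not large, by (3).

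We consider valuations $v:A_s\to[0,+\infty]$ that are positive on the maximal ideal, with the topology of pointwise convergence. Positive lower bounds on the variables define compact sets. The *depth* of $v$ is $\operatorname{dp}(v)=\min_i v(z_i)$. The group $G$ acts on valuations of $A$, because $\mathbf F_p[\mathfrak g]$ is the perfection of the dense subring $\mathbf F_p[\mathfrak h]$.

Let $\Sigma_s$ be the closed set of those $v$ such that every system of inequalities strictly satisfied by $v$ is large. Put $\Sigma=\Sigma_0$.

**Lemma II.1.** *A large system of lower bounds and equalities is satisfied by a point of $\Sigma_s$.*

*Proof.* Enumerate the pairs $(a,w)$, where $a$ is a polynomial without constant term and $w\in\mathbf Q_{>0}$. The inequality of Lemma I.3 survives localization. So, for each pair in turn, we can keep the system large while adding either $[a\ge w]$, or a new variable $U$ with $[U\ge1]$ and $[aU=w+1]$. The second alternative implies $[a\le w]$.

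Let $v(a)$ be the supremum of the $w$ for which the first alternative was chosen. Along the sequence, the gauges satisfy conditions on each $a$ that converge to $v(a)$. Testing on a vector of finite value shows that $v$ is a valuation satisfying the initial system. It extends by continuity to $A_s$, and it lies in $\Sigma_s$ by construction. ∎

**Proposition II.2.** *The set $\Sigma$ is nonempty and $G$-stable, and its points have depth $\le2$. Moreover $\Sigma_s$ is the inverse image of $\Sigma$.*

*Proof.* Nonemptiness and the depth bound follow from the two systems above. Let $\gamma\in G$, with $\gamma^{-1}H_c\gamma\subset H_0$. If $\nu$ has level $(m,P)$, then $\nu\circ\gamma^{-1}$ is a gauge of level $(m+c,P)$ with the same infimum on $\mathcal B$. For $g\in\mathbf F_p[\mathfrak h]$ and suitable lifts, $\gamma^{-1}g_{m+c}\gamma=(\gamma^{-1}\cdot g^{p^c})_m$. This proves stability.

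Restriction maps $\Sigma_{s+1}$ to $\Sigma_s$. Conversely, let $v\in\Sigma_s$. Its fibre is the Berkovich open unit disc over its completed residue field. Points algebraic over the uncompleted residue field are dense in this disc. Each is the unique zero of some $\Phi=\sum_{l\le j}h_lT^l$, provided we restrict, as Krasner's lemma allows, to polynomials $\Phi\in A_s[T]$ that stay irreducible over the completed field. Here $v(h_l)>v(h_j)>0$ for $l<j$. It suffices to show that such a zero belongs to $\Sigma_{s+1}$.

Choose finitely many $g_i$, including the variables and the $h_l$, and let $h$ be the product of those of finite valuation. Take $w_i<v(g_i)$ and $w>v(h)$ close to these values. The system $[g_i\ge w_i]$, $[h\le w]$ is large. By Lemma I.4(i), we may replace its last condition by $[U\ge1]$, $[hU=w+1]$. This forces every $g_i$ to have value close to $v(g_i)$.

Lemma I.4(ii) now adds $[T\ge\varepsilon]$ and $[\Phi\ge\kappa]$, with $\varepsilon$ fixed. Apply Lemma II.1 and forget $U$. Then refine the approximations, let $\kappa\to\infty$, and use compactness. ∎

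For a valuation $v$ of $A$, define
$$\sigma(v)=\sup\{c>0:\ cv\in\Sigma\},$$
with $\sup\emptyset=0$. This function is upper semicontinuous and $G$-invariant, and
$$\sigma(v)\le2/\operatorname{dp}(v).\tag{4}$$

### II.2. The maximum principle

**Proposition II.3.** *Suppose a point of $\Sigma_s$ strictly satisfies a system $[g_i\ge w_i]$. Then there are a point $v\in\Sigma_s$ satisfying it and a set $E$ of $e+s$ indices such that $v(\phi(g_E))=\deg\phi$ for every nonzero polynomial $\phi$ that is homogeneous for the weights $w_i$.*

*Proof.* By (B), $\overline M$ has a good $\mathfrak m_m$-adic filtration with pure graded module. Adjoining the variables shows that $M_s^+/p$ is pure of dimension $e+s$ over $R/p$. Apply (B) again, now to the weighted filtration of $R/p$, and lift by Lemma I.1. We obtain a valuation within $O(1)$ of $\omega_P$, uniformly in $P$, whose graded module is $Q[\bar p^{\pm1}]$, with $Q$ pure of dimension $e+s$ over $\mathbf F_p[\bar y]$.

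For any nonzero symbol there is thus a set $E$ of $e+s$ indices such that no nonzero element of $\mathbf F_p[\bar y_E]$ kills it. Apply this to approximations in $M$ of the elements of $\mathcal B$ that witness largeness. By the pigeonhole principle we may fix $E$. Localizing at $\phi(g_E)$ then changes the values of these elements by $O(1)$.

The system therefore stays large after adding $[\phi(g_E)=\deg\phi]$. Lemma II.1 gives a point for each $\phi$. Products handle finitely many $\phi$ at once, and compactness finishes the proof. ∎

**Corollary II.4.** *Let $B$ be an affinoid algebra over $\mathbf F_p((\tau))$, étale over the affine space with coordinates $z_1,\dots,z_N,x_1,\dots,x_s$, in which the $z_i$ are topologically nilpotent. Let $\varpi\in B$ be a topologically nilpotent unit. If $\sigma$ is not identically zero on the spectrum of $B$, then $\sigma(v)v(\varpi)$ attains its maximum at a point where the image of $B^\circ$ in the residue field has transcendence degree $\ge e+s$ over $\mathbf F_p$.*

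*Proof.* The maximum $\rho$ is the largest value of $v(\varpi)$ on unnormalized valuations of $B$ lying over $\Sigma$.

By [Hu, Prop. 1.7.1], $B$ is obtained from a closed polydisc by adjoining equally many power-bounded variables and polynomial equations. Approximate $\varpi$ by $\tau^{-a}f$, with $f$ polynomial, and adjoin $T_0$ with the equation $\tau^aT_0=f$. For $a$ large, also adjoin power-bounded variables with equations of the form
$$z_i^a=\tau x,\qquad \tau^a=T_0x,\tag{5}$$
one new variable for each equation. We now have $j$ polynomial equations over $\mathbf F_p$ in $z,\tau,T_0,x_1,\dots,x_{s+j-1}$.

For a large integer $l$, put $\tau'=\tau^{1/l}$ and $x'_i=\tau'x_i$. Apply Proposition II.3 in the variables $z,\tau',T_0,x'$, with the following weights:

- a weight $\rho'<\rho$ for $T_0$;
- a small weight $\varepsilon$ for every other variable;
- a large weight $\kappa$ for each $z_i^a-\tau x$, and for each other equation multiplied by $\tau$.

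Its hypothesis holds by Proposition II.2. At the resulting point, $\operatorname{dp}(v)\le2$ and (5) give $v(\tau)\le4a$. They then give $v(\tau)\ge\rho'/(a+1)$ and $v(z_i)\ge v(\tau)/2a$. So, for small $\varepsilon$, the set $E$ contains neither $\tau'$ nor any $z_i$. It has $e+s+j+1$ elements, so it contains at least $e+s$ of the $x'_i$.

Let $\varepsilon\to0$, then $l\to\infty$, and finally $\kappa\to\infty$ and $\rho'\to\rho$, taking limit points and fixing these $e+s$ indices. The first limit is trivial on the polynomial ring in the chosen $x'_i$. The later ones are trivial on the polynomial ring in the chosen $x_i$. The final limit is the required valuation of $B$. ∎

## III. Nilpotence of the support

From now until the end of Chapter IV, we assume that $M_{\rm rig}$ is $Z(\mathfrak g)$-finite.

### III.1. Higgs fields

Let $C$ be a complete algebraically closed nontrivially valued field containing $\mathbf F_q$; we enlarge it freely. Let $\mathcal X$ and $\mathcal X_{\mathbf Q_p}$ be its Fargues–Fontaine curves for $F$ and $\mathbf Q_p$. We use the following results of [FF], [KL] and [FS, Ch. II].

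- Every vector bundle is a sum of stable bundles $\mathcal O(a/b)$. Those of slope $\ge0$ are globally generated and have no $H^1$. Those of negative slope have no sections, and $H^0(\mathcal O)=F$.
- The Banach space $H^0(\mathcal O(1/a))$ is a perfectoid open unit disc with a Lubin–Tate group law. Multiplication by $\pi$ raises the coordinate to the power $q^a$. For $a=1$, the coordinate $T$ corresponds to $\ell(T)=\sum_{i\in\mathbf Z}\pi^i[T^{q^{-i}}]$.
- In a perfectoid family of bundles, the trivial locus is open and depends only on rank one points. Trivializations form a pro-étale $\mathrm{GL}_n(F)$-torsor over it.

A valuation of $A$ comes from a homomorphism $\mathfrak g\to1+\mathfrak m_C=H^0(\mathcal X_{\mathbf Q_p},\mathcal O(1))$. By the trace form, this is a *Higgs field*
$$\xi:\mathcal O^n\to\mathcal O^n\otimes\mathcal L$$
on $\mathcal X$, where $\mathcal L$ is the pullback of $\mathcal O(1)$ and has degree $d$. The group $G$ acts by conjugation. We write $\sigma(\xi)$ and $\operatorname{dp}(\xi)$. The sets $\{\operatorname{dp}>R\}$ form a basis of neighbourhoods of $0$.

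If $\xi$ is nilpotent, its *type* $\lambda$ is its generic Jordan type. Let $n_j$ be the number of parts of $\lambda$ greater than $j$, and put
$$d_\lambda=d\sum_{0\le j<j'}n_jn_{j'}.$$
The form $(X,Y)\mapsto\xi([X,Y])$ on $\mathfrak g$ has generic rank $2d_\lambda$.

### III.2. The Casimir relations

Let $\operatorname{ord}$ be the order of an operator on $\overline M$ for the $\mathfrak m_0$-adic filtration. We have $\operatorname{ord}(J_m)\ge p^{2m}$. By (1), for $a\in A$ the sequence $\min(p^{-m}\operatorname{ord}(a_m),p^{m-1})$ is nondecreasing, and its limit $o(a)$ satisfies $o(a^p)=p\,o(a)$. Thus $o$ is also defined on $\mathbf F_p[\mathfrak g]$.

**Lemma III.1.** (i) *Every $v\in\Sigma$ satisfies $v\ge\operatorname{dp}(v)\,o$.*

(ii) *For large $m$, the inclusion $a_m\overline M\subset J_m\overline M$ implies $o(a)\ge p^{m-1}$.*

*Proof.* (i) If $o(a)>j+N$, then (1) gives $a_mM^+\subset\mathfrak m_m^jM^++pM^+$ for large $m$. Let $r<\operatorname{dp}(v)$ and $w>v(a)$. Take a gauge, not identically infinite on $M$, satisfying $[z_i\ge r]$ and $[a\le w]$. Testing on an element of $M^+$ of minimal value gives $w\ge rj$. Now replace $a$ by $a^{p^i}$ and let $i\to\infty$.

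(ii) Commutators lie in $J_m$, so $a_m\mathfrak m_m^j\overline M\subset\mathfrak m_m^{j+p^m-1}\overline M$. By (1), $\operatorname{ord}(a_m)\ge p^m(p^m-N-2)$. ∎

**Proposition III.2.** *Every $\xi\in\Sigma$ is nilpotent.*

*Proof.* For $a=\sum c_X[X]\in\mathbf Q_p[\mathfrak g]$, put $a_m=\sum c_X\exp(p^mX)$. For $\kappa>0$, let $o_\kappa(a)$ be the lower limit of $p^{-m}$ times the order of $a_m$ for $\omega_{1,\kappa p^m}$. The failure of $a\mapsto a_m$ to be multiplicative comes from $H_{2m-O(1)}$ and disappears in this limit. So $o_\kappa$ is a ring filtration, with $o_\kappa(pa)=o_\kappa(a)+\kappa$.

For $a\in\mathbf Z_p[\mathfrak g]$, the operator $a_m$ does not decrease $\omega_{1,P_0}$. Its matrix in the basis (2) therefore gives
$$\min(o(\bar a),\kappa)\le o_\kappa(a)\le o(\bar a).$$
This extends to the $p$-adic completion $W(\mathbf F_p[\mathfrak g])$. Applying it to Teichmüller lifts and their $p$-power roots gives $o_\kappa([c])=o(c)$. Consequently, for $\kappa$ outside a countable set depending on the $c_j$,
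$$o_\kappa\Big(\sum p^j[c_j]\Big)=\min_j\,(j\kappa+o(c_j)),\tag{6}$$
since a finite minimum is then attained only once.

Let $Q$ be a homogeneous invariant polynomial of positive degree on $\mathfrak g^*$. After replacing it by a power, it is the symbol of an element of $Z(\mathfrak g)$ killing $M_{\rm rig}$. The operators $p^mX_i=\log(1+z_{i,m})$ have order $\ge-O(p^m)$. Moreover $Q(p^mX)$ acts as $p^m$ times a polynomial in them, of bounded degree and bounded coefficients.

Let $a_k$ be obtained by substituting the $k$-th partial sums of $\log[X_i]$ in $Q$. The logarithms converge uniformly in $m$ for the normalized order, so $o_\kappa(a_k)\to\infty$. Choose $\kappa$ such that (6) holds for every $a_k$. By Lemma III.1(i), the images of the $a_k$ in $W(\mathcal O_C)[1/p]$ tend to zero for a Gauss norm. Hence $Q(\xi)=0$. ∎

### III.3. A Bernstein inequality

**Proposition III.3.** *If $\xi\in\Sigma$ has type $\lambda$, then $d_\lambda\le e$.*

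We first prove an interpolation estimate on $\mathcal X_{\mathbf Q_p}$. Write $V=H^0(\mathcal O(1))^r=(1+\mathfrak m_C)^r$ additively, with coordinates $z_1,\dots,z_r$, and put $V_j=\{v(z_i)\ge p^j\}=p^jV_0$. Let $v(f,S)$ be the infimum of $v(f)$ on $S$.

**Lemma III.4.** *Let $\Omega:\mathcal O^r\to\mathcal O(1)^r$ be injective. There is an integer $c$ such that, for every nonzero polynomial $f$ and integer $w\ge1$, some $u\in p^{-c}\mathbf Z_p^r$ satisfies $\Omega u\in V_{-c}$ and*
$$v(f,\Omega u+V_w)-v(f,V_{-c})\le cw^r\big(v(f,V_0)-v(f,V_{-c})\big).$$

*Proof.* Factor $\Omega$ as $\mathcal O^r=\mathcal E_0\subset\dots\subset\mathcal E_r=\mathcal O(1)^r$, with quotients of length one. All the $\mathcal E_i$ have slopes $\ge0$. So $H^0(\mathcal E_i)$ surjects onto $\mathcal E_i/\mathcal E_{i-1}$, and the positive part of $\mathcal E_i$ maps nontrivially to this quotient. For $a>r$, global generation gives a map $\iota_i:\mathcal O(1/a)\to\mathcal E_i$ that surjects onto the quotient. The kernel of this surjection is $\mathcal O^a$. Let $\Gamma\simeq\mathbf Z_p^a$ be a lattice in its sections.

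Here is the one-variable estimate. Let $\phi$ be a function bounded by $1$ on the perfectoid disc $\{v(x)\ge b\}\subset H^0(\mathcal O(1/a))$, with $v(\phi(0))=D$. Suppose $x_0+\Gamma\subset\{v(x)\ge2b\}$. We claim that $v(\phi)=O(wD)$ at some point of $x_0+\Gamma+\{v(x)\ge p^{aw}\}$.

By approximation, $\phi$ is a $p$-power root of a polynomial. Thus
$$v(\phi(x))=c_0+\sum_\alpha m_\alpha\max(0,v(x-\alpha)-b),\qquad c_0,m_\alpha\ge0.$$
The zeros with $v(\alpha)<2b$ contribute the same at $x$ as at $0$. The others have total mass $\le D/b$. The set $\{x\in x_0+\Gamma: v(x-\alpha)\ge\rho\}$ has Haar measure $O(1/\rho)$. So the mean of $\min(v(x-\alpha),p^{aw})$ is $O(w)$, which proves the claim.

Normalize $v(f,V_{-c})=0$, and start at a point of $V_0$ realizing $v(f,V_0)$. Suppose we have reached $\eta+\epsilon$, with $\eta$ bounded in $H^0(\mathcal E_i)$ and $\epsilon\in V_w$. The open mapping theorem gives a bounded $x_0$ with $\eta+\iota_i(x_0)\in H^0(\mathcal E_{i-1})$. Apply the claim to $f(\eta+\epsilon+\iota_i(x))$, with $w+O(1)$ in place of $w$. This moves us from $i$ to $i-1$ and multiplies the bound on $v(f)$ by $O(w)$. All discs used map into a ball $V_{-c}$ independent of $f$ and $w$. After $r$ steps we obtain the lemma. ∎

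*Proof of Proposition III.3.* Suppose $d_\lambda>e$, and put $r=2e+1$. After renumbering, there are $Y_1,\dots,Y_r\in\mathfrak h$ such that the matrix $\Omega=(\xi([X_i,Y_j]))_{i,j\le r}$ is nonsingular.

The $A$-module $Q=\overline M/J_m\overline M$ has dimension $O(p^{2me})$ over $\mathbf F_p$. Let $q=\sum t_iq_i$ be its generic vector, over $k=\mathbf F_p(t_i)$. By counting monomials, $q$ is killed by a nonzero $g\in k[z_1,\dots,z_r]$ of degree $O(p^{m(1-1/r)})$. Differentiating gives $gq_i=-(\partial g/\partial t_i)q$, so $g^2$ kills $Q\otimes k$.

Let $f\in\mathbf F_p[z_1,\dots,z_r]$ be a nonzero component of $g^2$ in an $\mathbf F_p$-basis of $k$. It kills $Q$, and Lemma III.1 gives
$$v(f(\gamma\xi))\ge\operatorname{dp}(\xi)p^{m-1}\qquad(\gamma\in H_0).\tag{7}$$

Choose $w$ with $cw^r\le p^{w/2r}$. For $\gamma$ close enough to $1$ and $j$ large, replacing $\gamma$ by $\gamma\exp(p^j\sum u_iY_i)$ translates the projection of $\gamma\xi$ to $V$ by $p^j\Omega u$, modulo $V_{j+w}$. We can therefore apply Lemma III.4 at the successive scales $j=j_0,j_0+w,\dots$, with $j_0$ independent of $m$.

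We obtain points $\eta_j$ in the projection of $H_0\xi$. Put $D_j=v(f,\eta_j+V_j)-v(f,\eta_j+V_{j-c})$. Then
$$D_{j+w}\le cw^rD_j,\qquad v(f,\eta_{j+w}+V_{j+w})\le v(f,\eta_j+V_j)+cw^rD_j.$$
The initial values are $O(\deg f)$, so $v(f,\eta_j+V_j)=O(p^{j/2r}\deg f)$. For $m\le j\le m+w$, this is $O(p^{m(1-1/2r)})$. But (7) bounds it below by a positive multiple of $p^m$, a contradiction. ∎

## IV. Modifications of nilpotent Higgs fields

The aim of this chapter is to show that $\mathcal B$ cannot exist.

### IV.1. The number of parameters

For a valued field $K\supset\mathbf F_p$, let $\dim K$ be the transcendence degree of its residue field plus the rational rank of its value group. This is unchanged by completion and algebraic extension. Adjoining one element increases it by at most one.

**Proposition IV.1.** *If $\xi$ has type $\lambda$, the field generated by its coordinates $z_i$ has dimension $\le d_\lambda$.*

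*Proof.* Assume $\xi\ne0$, and let $C$ be the completed algebraic closure of that field. For large $l$, let
$$\mathcal G=\bigoplus_a\bigoplus_{0\le i<\lambda_a}\mathcal O(l)\otimes\mathcal L^i,$$
with the shift $x$ as Higgs field. Filter $\mathcal G$ and $\mathcal E=\mathcal O^n$ by the saturated images of the powers of their Higgs fields. Morphisms of Higgs bundles $\mathcal E\to\mathcal G$ are the sections of
$$\mathcal F=\bigoplus_a\mathcal Hom(\mathcal E/\mathcal E^{\lambda_a},\mathcal O(l)).$$
Put $a_j=\deg\operatorname{gr}^j\mathcal G-\deg\operatorname{gr}^j\mathcal E$. We have $\deg\operatorname{gr}^j\mathcal G=n_jl+d\sum_{j'>j}n_{j'}$ and $\deg\mathcal F=\sum_jn_j(n_jl-\deg\operatorname{gr}^j\mathcal E)$. Hence
$$\sum_j n_ja_j=\deg\mathcal F+d_\lambda.\tag{8}$$

The bundle $\mathcal F$ contains a trivial subsheaf of colength $\deg\mathcal F$, and its sections surject onto the quotient. Over an extension of $C$, choose a section $s_1$ whose $\deg\mathcal F$ Teichmüller digits in this quotient have residues algebraically independent over the residue field of $C$. Choose an injective morphism $s_0$ over $C$. Some $s=s_0+\pi^is_1$ is injective. Any complete algebraically closed field of definition of $(\xi,s)$ has dimension at least $\dim C+\deg\mathcal F$.

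We now count the parameters needed to specify $\mathcal E\subset\mathcal G$, by descending induction on $j$. Suppose $\mathcal E^{j+1}$ is given. Then $\operatorname{gr}^j\mathcal E$ has colength $a_j-a_{j+1}$ in $x^{-1}(\operatorname{gr}^{j+1}\mathcal E)$. Each elementary modification requires a point and a hyperplane, hence $n_j$ parameters.

Next, the possible $\mathcal E^j$ form a torsor under
$$\operatorname{Hom}\big(\operatorname{gr}^j\mathcal E,\ \ker(x\mid\mathcal G^{j+1}/\mathcal E^{j+1})\big).$$
This torsor has a point over the field already obtained, since it is defined by linear equations. The kernel of $x$ has the same length as its cokernel, namely $a_{j+1}$. So this step requires $n_ja_{j+1}$ further parameters.

Thus the subsheaf is defined over a complete algebraically closed field of dimension $\le\sum n_ja_j$. It is trivial over that field, with the same global sections, so $\xi$ and $s$ are defined there too. Now use (8). ∎

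### IV.2. Discs of modifications

Let $\xi$ have type $\lambda$. A nonzero $\tau\in\mathfrak m_C$ defines a point $y$ of $\mathcal X$, with local equation $t=\pi-[\tau]$, completed local ring $B_{\rm dR}^+$ and residue map $\theta$. We use the resulting trivializations of $\mathcal O(1)$ and $\mathcal L$ at $y$.

Assume $\theta(\xi)$ has type $\lambda$. Choose a basis of $(B_{\rm dR}^+)^n$ in which $\xi$ is the Jordan matrix $x\in\mathrm M_n(F)$, and let $\mathfrak z$ be the commutant of $x$. Let $\delta\in x\mathfrak z$ be nonzero. Applying $1+\ell(T)\delta/t$ to the lattice at $y$ gives a Higgs bundle $\xi_T$, again of type $\lambda$.

**Proposition IV.2.** *Suppose $d_\lambda=e$, and let $b\in\mathbf Q_{>0}\,v(\tau)$. Assume the bundle of $\xi_T$ is trivial whenever $v(T)\ge b$, over all extensions of $C$. Then $\sigma(\xi_T)\ge\sigma(\xi)$ at the Gauss point $T$ of this disc.*

*Proof.* We may assume $\sigma(\xi)>0$. We work with perfectoid spaces over $\mathbf F_q((\tau^{1/p^\infty}))$ and their Berkovich spectra, normalized by $v(\tau)=1$.

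*Step 1: a symmetric correspondence.* Choose an affine open subset of $\mathrm M_n$ that meets the orbit of $x$ and no other nilpotent orbit of the same or smaller dimension. Shrink it so that the orbit map has a section over its intersection with the orbit. Let $\mathcal D$ be the open part of the polydisc of Higgs fields on which $\theta(\xi)$ lies in this subset. Let $\mathcal Z\subset\mathcal D$ be the locus of type $\lambda$.

Locally, $\mathcal Z$ is an intersection of rational subsets: it is defined by the equations of the orbit closure at the infinitely many points $\pi=[\tau^j]$. By Propositions III.2 and III.3, every point of $\mathcal D$ with $\sigma>0$ lies in $\mathcal Z$. Since $G$ is Zariski dense, any field of type $\lambda$, both generically and at $y$, has a conjugate in $\mathcal Z$.

Consider the groups
$$\mathbf U=1+\sum_{k\ge1}t^{-k}x^k\mathfrak z\otimes B_{\rm dR}^+,\qquad \mathbf U^+=1+x\mathfrak z\otimes B_{\rm dR}^+.$$
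The second is the stabilizer in the first of the standard lattice. Choose a basis $(\delta_i)$ of $x\mathfrak z$ that contains $\delta$, is adapted to the filtration $x^k\mathfrak z$, and has nondecreasing levels $k_i$. Put
$$u(T)=\prod_i\Big(1+\sum_{j=1}^{k_i}\ell(T_{ij})t^{-j}\delta_i\Big).$$
To represent a given class of $\mathbf U/\mathbf U^+$ in this way, proceed by increasing level and decreasing pole order. Each step prescribes one value $\theta(\ell(T_{ij}))$, and its solutions form a torsor under a rank one $F$-local system.

On $\mathcal Z$, the section of the orbit map provides a Jordan basis. We multiply it by a unit of $\mathfrak z\otimes B_{\rm dR}^+$ with finitely many Teichmüller digits $\zeta$. This reaches any Jordan basis to the precision that matters for these lattices. The parameters $(\zeta,(T_{ij}))$ range over an open subset $\mathcal T$ of some $\mathbf A^s$, and each point of $\mathcal Z\times\mathcal T$ defines a modification, by $u(T)$.

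Let $Y$ classify pairs of points $(\xi,\zeta,T)$ and $(\xi',\zeta,T')$, together with an isomorphism of Higgs bundles away from $y$ that identifies each with the indicated modification of the other. Let
$$\beta,\alpha:Y\to\mathcal Z\times\mathcal T$$
be the first and second projections. The relation of differing by $\mathbf U$ is symmetric. So both projections are composites of open immersions, $G$-torsors and the torsors just described. The image of $\beta$ is the open locus where the modification is trivial.

*Step 2: the maximum principle on $Y$.* Locally, the structure group of each torsor reduces to a compact open subgroup. So $\alpha$ and $\beta$ are open. Each point of $Y$ also lies in the interior of a *chart*: an affinoid that is pro-finite étale, through $\alpha$, over the part above $\mathcal Z$ of an affinoid étale over $\mathcal D\times\mathcal T$. Rational subsets of charts are charts.

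A chart is a limit of perfections of affinoids as in Corollary II.4, and it maps onto the locus $\sigma>0$ of each. Approximating $\varpi$ at a finite stage shows that Corollary II.4 holds for $\sigma\circ\alpha$ on every chart.

By $G$-invariance, $\sigma\circ\alpha=\psi\circ\beta$ for an upper semicontinuous function $\psi$ on the image of $\beta$.

*Step 3: localization.* Our disc $\mathbf D$ is obtained by varying one coordinate $T$ above a point $x_0$ of $\mathcal Z\times\mathbf A^{s-1}$. Choose a small affinoid neighbourhood $V=\{|f_i|\le1\}$ of $x_0$ such that $S=V\times\mathbf D$ lies in the image of $\beta$. Write $\mathbf D=\{|f_0|\le1\}$, with $f_0$ a monomial in $T$ and $\tau$.

Let $E\subset S$ be the compact set where $\psi$ is maximal. Successively maximizing the absolute values of a dense sequence of functions shrinks $E$ to a point $x_1$. Choose a chart $W$ whose interior $W^\circ$ meets $\beta^{-1}(x_1)$ and whose boundary does not. This is possible by adjusting the radii defining $W$, since a function takes only countably many absolute values on a profinite fibre. Then $U=\beta(W^\circ)\setminus\beta(\partial W)$ is an open neighbourhood of $x_1$.

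A suitable product $h$ of powers of finitely many functions in the sequence attains its maximum absolute value on $E$ only inside $U$. Scale $h$ so that $v(h)\ge0$ on $S$, and choose an integer $c>\min_Ev(h)$. By compactness, for all large integers $l$, the function $\psi\cdot(l-v(h))$ attains its maximum on $S$ only in $U\cap\{v(h)<c\}$.

Apply Step 2 to $W\cap\beta^{-1}(S)\cap\{v(h)\le c\}$, with $\varpi=\tau^l/h$. The resulting maximum point lies in $W^\circ$ and has $v(h)<c$. At this point, the residues of all power-bounded functions are therefore algebraic over the field generated by $\bar f_0$ and the $\bar f_i$. That field has transcendence degree at least $e+s$.

By Proposition IV.1, the residue field at any point of $V$ has transcendence degree at most $e+s-1$. So $\bar f_0$ is transcendental over it, and the image of our maximum point is the Gauss point of its fibre over $V$. The value of $\psi$ there is at least $(1-c/l)\sigma(\xi)$. Let $l\to\infty$ and shrink $V$ to $x_0$. Continuity of the Gauss section and upper semicontinuity of $\psi$ finish the proof. ∎

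### IV.3. Making a Higgs field small

**Proposition IV.3.** *If $\xi$ has type $\lambda$ and $d_\lambda=e$, then $\sigma(\xi)=0$.*

Decompose the generic fibre of $(\mathcal O^n,\xi)$ into Jordan blocks, with projectors $\epsilon_a$. Let $\Delta$ be the set of nonzero operators $\xi^k\epsilon_a$ with $k\ge1$. A *configuration*, over an extension of $C$, consists of:

- a $\Delta$-stable filtration of the generic fibre;
- for each graded piece, a trivial $\xi$-stable bundle $\mathcal W_i$ having that piece as generic fibre;
- a finite set $Z$ of points outside which the $\epsilon_a$ are regular, $\xi$ has type $\lambda$, and the $\mathcal W_i$ agree with the corresponding subquotients of $\mathcal O^n$.

A *move* chooses $y\notin Z$, $\delta\in\Delta$ and a disc on which the modifications of all the $\mathcal W_i$ by $1+\ell(T)\delta/t$ are trivial. It performs the modification at the Gauss point and adds $y$ to $Z$. Field extensions are allowed at every step.

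Fix $R>0$. A configuration is *contractible* if finitely many moves make every graded Higgs field have depth $>R$ in some trivialization.

**Lemma IV.4.** (i) *Suppose a configuration becomes contractible after its filtration is refined by trivial $\Delta$-stable subbundles. Then it is contractible.*

(ii) *Consider a family of configurations over a disc, with fixed filtration and fixed $Z$. If the configuration at the centre is contractible, so are those in some smaller disc, over all field extensions.*

*Proof.* (i) Use the same moves. They commute with passage to graded pieces, and extensions of trivial bundles are trivial. At the end, conjugation by a diagonal matrix makes the off-diagonal blocks as small as needed.

(ii) Use induction on the number of moves. With no move, the assertion follows from the existence of local trivializations on a torsor. Otherwise, the first move remains allowed near the centre, because triviality is open and the disc of the move is compact. Apply the induction hypothesis to the family obtained after that move, passing to common field extensions. ∎

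For a line subbundle $\mathcal I$ of a trivial bundle $\mathcal W$, its *span* is the smallest trivial subbundle containing it. The corank of the span is $\dim_FH^0(\mathcal K)$, where $\mathcal K=(\mathcal W/\mathcal I)^\vee$.

**Lemma IV.5.** *Let $\delta$ be a nilpotent endomorphism of $\mathcal W$ near $y$ that kills $\mathcal I$. Modify by $1+\pi^j\ell(T)\delta/t$, where $T$ is a fixed Gauss point. For large $j$, the rank of the span of $\mathcal I$ does not decrease. It increases if $\delta$ does not preserve the fibre of the span at $y$.*

*Proof.* On the Banach space $H^0(\mathcal K(ny))$, let $\operatorname{pp}$ be the principal part at $y$, and put $\chi(s)=\operatorname{pp}(\ell(T)s\delta/t)$. The sections of the modified $\mathcal K$ form the kernel of $\operatorname{pp}+\pi^j\chi$.

The map $\operatorname{pp}$ has finite-dimensional kernel $H^0(\mathcal K)$. It has closed image, because on $H^0(\mathcal W^\vee(ny))$ it is onto the principal parts with finite-dimensional kernel. It is therefore bounded below on a complement of its kernel. So the dimension of the kernel cannot increase for large $j$. If it stays the same for infinitely many $j$, dividing by $\pi^j$ and passing to the limit gives $\chi(H^0(\mathcal K))\subset\operatorname{im}(\operatorname{pp})$.

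Suppose $\delta$ does not preserve the fibre of the span. Then for some $s\in H^0(\mathcal K)$, the vector $s\delta(y)$ is nonzero in the fibre of $\mathcal K^-=\mathcal K/(H^0(\mathcal K)\otimes\mathcal O)$. The bundle $\mathcal K^-$ has negative slopes. Its elementary enlargement $\mathcal K'$ along this vector thus has slopes $\le0$, so $H^0(\mathcal K')$ is unchanged by field extension.

The inclusion above would give a section of $\mathcal K'$ with principal part $\theta(\ell(T))s\delta(y)/t$. This is impossible, because $\theta(\ell(T))$ is not defined over the original field. ∎

*Proof of Proposition IV.3.* We show that every configuration is contractible, by descending induction on the length of its filtration. If $\Delta$ acts by zero on all graded pieces, so does $\xi$, and there is nothing to prove.

Otherwise choose $\delta=\xi^k\epsilon_a$ acting nontrivially on some piece, with $k$ maximal. Then $\Delta\delta=0$ on every piece. The image of $\delta$ in a piece is a subquotient of a single Jordan block and is killed by $\xi$, so it has rank at most one. On each piece where $\delta\ne0$, let $\mathcal I_i\subset\mathcal W_i$ be its saturated image. This line bundle has degree $\le0$.

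We use a second induction on $-\sum\deg\mathcal I_i$, and a third on the sum of the coranks of the spans.

*Case 1: some span is a proper $\Delta$-stable subbundle.* Refine the filtration and apply Lemma IV.4(i).

*Case 2: some span is not stable under some $\delta'\in\Delta$.* Make a move by $\delta'$ at a general point $y$, using a small disc. The degrees of the $\mathcal I_i$ do not change, since $\delta'$ kills them. By Lemma IV.5, the sum of the coranks drops.

*Case 3: every $\mathcal I_i$ spans $\mathcal W_i$.* Extend the field and choose $y\notin Z$ not defined over the old one. Then no nonzero map $\mathcal W_i\to\mathcal O$ vanishes on the fibre of $\mathcal I_i$ at $y$. The bundle
$$\mathcal W_i^+=\mathcal W_i+\mathcal I_i(y)$$
has degree one, slopes $\ge0$, and no nonzero map to $\mathcal O$. So it is the stable bundle $\mathcal O(1/r)$, where $r$ is its rank. Every subsheaf of colength one is semistable of degree zero, hence trivial.

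Choose a local basis of $\mathcal W_i$ with $\delta e_r=e_1$ and $\delta e_j=0$ for $j<r$. The modification by $1+\ell(T)\delta/t$ has lattice
$$\langle e_1,\dots,e_{r-1},\ e_r+ce_1/t\rangle,\qquad c=\theta(\ell(T)).$$
These are subsheaves of colength one in $\mathcal W_i^+$, so the move is allowed on every disc. The family extends to $c=\infty$, with lattice
$$\langle e_1/t,\ e_2,\dots,e_{r-1},\ te_r\rangle.$$
This is again trivial and $\xi$-stable, and the degree of $\mathcal I_i$ has increased by one. By induction, the configuration at $\infty$ is contractible. By Lemma IV.4(ii), so are all those with $|c|$ large. As the radius of the disc tends to $1$, the value $|\theta(\ell(T))|$ at its Gauss point tends to infinity. One move therefore reaches a contractible configuration.

This completes the induction. Apply it to $\xi$ with the trivial filtration. By Proposition IV.2, no move decreases $\sigma$. By (4), $\sigma(\xi)\le2/R$, and $R$ is arbitrary. ∎

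**Theorem IV.6.** *If $\overline M$ is pure and $M_{\rm rig}$ is $Z(\mathfrak g)$-finite, every bounded $G$-stable subset of $M_{\rm rig}$ lies in some $p^{-c}M^+$.*

*Proof.* Otherwise construct $\Sigma$ from a counterexample $\mathcal B$. Proposition II.3, applied to the variables $z_i$ with a small weight, gives $\xi\in\Sigma$ whose coordinates generate a field of dimension $\ge e$. This $\xi$ is nilpotent by Proposition III.2. Its type satisfies $d_\lambda\ge e$ by Proposition IV.1, and $d_\lambda\le e$ by Proposition III.3. Proposition IV.3 now gives $\sigma(\xi)=0$, whereas $\sigma\ge1$ on $\Sigma$. ∎

## V. Universal unitary completions

### V.1. A dual formulation

Let $\Pi$ be admissible and unitary. Let $M^+$ be the unit ball of $M=\Pi^*$ for an invariant norm, regarded as a $\Lambda_0$-module. By [ST, Th. 7.1], $\Pi^{\rm an}$ is dense in $\Pi$, its strong dual is $M_{\rm rig}$, and the functor $M\mapsto M_{\rm rig}$ is exact. Consider the property

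**(P)** *every bounded $G$-stable subset of $M_{\rm rig}$ lies in some $p^{-c}M^+$.*

**Lemma V.1.** *Property* (P) *is equivalent to assertion* (i) *of Theorem 0.1, and is stable under extensions.*

*Proof.* The space $\Pi^{\rm an}$ is barrelled, so bounded subsets of its dual are equicontinuous. By Hahn–Banach, (P) says that every continuous invariant seminorm on $\Pi^{\rm an}$ is dominated by a multiple of the norm of $\Pi$. By density, this is (i).

Suppose $0\to M'\to M\to M''\to0$ is exact and the outer terms satisfy (P). A bounded $G$-stable set $\mathcal B$ lies in $p^{-c}M^++M'_{\rm rig}$ for some $c$. Apply (P) for $M'$ to $(\mathcal B+p^{-c}M^+)\cap M'_{\rm rig}$. ∎

### V.2. Proof of Theorem 0.1 and Corollary 0.2

Assume (ii). Grade does not change on passing to an open subgroup, so the dimension filtration of $M^+$ is $G$-stable. Its graded pieces are pure and have no $p$-torsion. By Lemma V.1, we may assume $M^+$ is pure, of grade $j$.

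By (G), there is a largest lattice in $M$ containing $M^+$ with quotient of grade $\ge j+2$. It is $G$-stable by uniqueness. Its reduction modulo $p$ has grade $\ge j+1$ over $\Lambda_0$ and, by maximality, no nonzero submodule of grade $\ge j+2$. That reduction is therefore pure. Theorem IV.6 gives (P), hence (i).

Conversely, assume (P), and let $E=\operatorname{End}_G(M^+)$. Suppose that for every $j$ there is $a_j\in E\setminus pE$ with $a_jM^+\subset\mathfrak m_0^{j^2}M^+$. The set $\bigcup_jp^{-j}a_jM^+$ is $G$-stable. It is bounded in $M_{\rm rig}$, because $\omega_{1,P}\ge j^2-jP$ on its $j$-th term. Property (P) then gives $a_j\in pE$ for large $j$, a contradiction.

So $pE$ contains the kernel of $E\to\operatorname{End}(M^+/\mathfrak m_0^{j^2}M^+)$ for some $j$. Hence $E/pE$ is finite, and $\operatorname{End}_G(\Pi)$ is finite-dimensional. By (i), the action of $Z(\mathfrak g)$ on $\Pi^{\rm an}$ factors through this algebra. This proves (ii) and the second assertion of Corollary 0.2. Full faithfulness follows directly from (i). ∎
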